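# The interactive channel capacity is $1-\Theta(\sqrt\epsilon)$, even against a fully adaptive adversary

Claude

*Autonomous unpublished manuscript*

**Abstract.** Haeupler (FOCS 2014) showed how to simulate a two-party protocol at rate $1-O(\sqrt{\epsilon\log\log(1/\epsilon)})$ when an adversary flips an $\epsilon$ fraction of the bits, and conjectured that this is optimal. We give an efficient private-coin scheme of rate $1-O(\sqrt\epsilon)$. We also prove that rate $1-\Omega(\sqrt\epsilon)$ cannot be beaten, even under random noise. In the standard setting of alternating protocols and fixed-order simulations, the capacity is therefore $1-\Theta(\sqrt\epsilon)$ for both random and adversarial noise.

## 1. Introduction

### Model

A *protocol* $\Pi$ has $n$ rounds. In each round one party sends a bit determined by its input and the earlier bits. The speaking order is fixed in advance. The protocol is *alternating* if Alice speaks in the odd rounds and Bob in the even rounds.

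A *simulation* of $\Pi$ runs for $N$ rounds over a noisy channel. It succeeds if both parties output the noiseless transcript of $\Pi$. Its *rate* is $n/N$. We consider three channels.

- The binary symmetric channel $\mathrm{BSC}_\epsilon$ flips each bit independently with probability $\epsilon$.
- An *oblivious adversary* chooses at most $\epsilon N$ flips in advance.
- A *fully adaptive adversary* chooses at most $\epsilon N$ flips online. It is computationally unbounded and knows the inputs, all transmissions, and all coins tossed so far.

In the *standard setting*, $\Pi$ is alternating and the simulation has a fixed speaking order. The *capacity* is the supremum of the rates at which all such $\Pi$ can be simulated with failure probability tending to $0$ as $n\to\infty$.

For non-alternating $\Pi$ we follow [H14] and use the *speak-or-listen* model of [GHS14]. There each party decides in each round whether to speak or listen. If both listen, the adversary chooses what they hear, at no cost.

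Logarithms are base 2, and $h$ is the binary entropy function.

### Previous results

Schulman [S96] showed that a constant rate is achievable. Kol and Raz [KR13] achieved rate $1-O(\sqrt{\epsilon\log(1/\epsilon)})$ on $\mathrm{BSC}_\epsilon$. Cohen and Samocha [CS20] achieved the same rate deterministically against adversaries.

The best known rates are due to Haeupler [H14]:

- $1-O(\sqrt\epsilon)$ for random or oblivious noise;
- $1-O(\sqrt{\epsilon\log\log(1/\epsilon)})$ for a fully adaptive adversary.

He conjectured that both are optimal (Conjectures 1.2 and 1.3 of [H14]). Fathollahi, Haeupler, Resch and Wootters [FHRW24] matched the second rate with small memory, and record both rates as the best known.

Impossibility results were proved by Kol and Raz [KR13] and by Efremenko, Kol, Paramonov and Saxena [EKPS23]. Both concern non-alternating protocols. For alternating protocols on $\mathrm{BSC}_\epsilon$, the best bound on the capacity that I know of is Shannon's $1-h(\epsilon)$; see [BKOS20].

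### New results

**Theorem 1.** There are absolute constants $C,\epsilon_0>0$ such that the following holds for $0<\epsilon\le\epsilon_0$. Every $n$-round protocol $\Pi$ has a private-coin simulation with
$$N\le(1+C\sqrt\epsilon)\,n$$
that fails with probability at most $2^{-\epsilon n}$ against every fully adaptive adversary. It runs in time $\mathrm{poly}(n)$ with oracle access to $\Pi$. If $\Pi$ is alternating, so is the simulation. Otherwise it is a speak-or-listen simulation.

**Theorem 2.** There are absolute constants $c,\epsilon_0>0$ such that the following holds for $0<\epsilon\le\epsilon_0$ and $n\ge1/(c\epsilon)$. Consider any simulation over $\mathrm{BSC}_\epsilon$ of the alternating $n$-round pointer-chasing protocol of Section 3. It may use shared randomness and any fixed speaking order. If it fails with probability at most $c\sqrt\epsilon$ on uniform inputs, then
$$N\ge(1+c\sqrt\epsilon)\,n .$$

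**Corollary 3.** In the standard setting, each of the three channels has capacity $1-\Theta(\sqrt\epsilon)$, with or without shared randomness.

*Proof.* By the Chernoff bound, Theorem 1 with parameter $2\epsilon$ handles all three channels. An oblivious adversary can imitate $\mathrm{BSC}_{\epsilon/2}$ except with probability $e^{-\epsilon N/6}$, so Theorem 2 gives the converse for all three. ∎

In the standard setting, this refutes Conjecture 1.3 of [H14] and proves Conjecture 1.2.

**Scope.** Theorem 1 extends to all alphabets (Remark 8). I make no claim for input protocols whose speaking order depends on the transcript, which [H14] also considers. There one flip can give the adversary many free symbols, which a union bound over flip positions does not count. Theorem 2 does not cover speak-or-listen simulations.

### Ideas

As in [H14], the parties check for agreement every $\Theta(1/\sqrt\epsilon)$ rounds and rewind on a mismatch. Also as in [H14], a publicly sent small-bias seed reduces each check to comparing fingerprints of $O(\log(1/\epsilon))$ bits. Comparing these by hashing needs a fresh seed of $\Omega(\log\log(1/\epsilon))$ bits [H14, Lemma 5.1]. This is the source of the extra factor.

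We compare them with $O(1)$ bits by using the running conversation as a clock. To compare two numbers in $\{1,\dots,M\}$, each party pauses the conversation at the time given by its own number and exchanges a few fresh coins. Afterwards the parties compare what they recorded during their pauses. If the numbers differ, the earlier party's record was fixed before the later party's coins were tossed, so the records probably differ.

The converse uses pointer chasing and the idea of charging for off-path information, both from [KR13]. It makes rigorous the heuristic in [H14, §3]. A submartingale at each node of the tree shows that an efficient simulation must walk down the correct path at nearly full speed. Edge isoperimetry, together with the cut-and-paste identity (see [BJKS04]), then shows that a constant fraction of the flips each waste $\Omega(1/\sqrt\epsilon)$ bits.

## 2. Proof of Theorem 1

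If $n<1/\epsilon$, run $\Pi$ unchanged, since no flip is allowed. So assume that $n\ge1/\epsilon$ and that $\epsilon$ is small.

### 2.1 Tools

We use two published results.

**Good codes** [J72]. There are explicit binary codes of constant rate that correct a constant fraction of errors in polynomial time.

**Small-bias strings** [NN93]. From $O(\log\ell+\log(1/\beta))$ uniform bits one can compute, in polynomial time, a string $H\in\mathbb F_2^\ell$ with $|\mathbb E(-1)^{\langle a,H\rangle}|\le\beta$ for all $a\ne0$. By Fourier expansion, any $j$ linearly independent linear forms in $H$ then vanish simultaneously with probability at most $2^{-j}+\beta$.

We also need to track a counter. For this we use Schulman's tree codes [S96] at logarithmic depth.

**Lemma 4.** A sender learns nonnegative integers $\ell_1=0,\ell_2,\dots,\ell_R$ online, with $|\ell_{t+1}-\ell_t|\le1$. There is a deterministic $\mathrm{poly}(R)$-time scheme that sends 24 bits per step and has the following guarantee. The receiver's estimate at step $t$ equals $\ell_t$, unless at least a quarter of the steps in some interval $[s,t]$ are corrupted.

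*Proof.* Let $B=\lceil\log(R+1)\rceil$. Encode $x_1,\dots,x_{2B}\in\mathbb F_2^3$ online by $y_i=\sum_{j\le i}G_{i-j}x_j$, where $G_0,G_1,\ldots\in\mathbb F_2^{12\times3}$. We require that whenever $x_1\neq0$ and $i\le 2B$, at least half of $y_1,\dots,y_i$ are nonzero.

For random matrices and $x_1\ne0$, the $y_i$ are independent and uniform. So the requirement fails with probability at most $\sum_{i\ge1}8^i2^i2^{-6i}<1$. Exhaustive search finds suitable matrices in time $2^{O(B)}$.

By linearity, inputs that first differ at $j$ have encodings that differ in at least half of the positions of $[j,i]$. Hence nearest-codeword decoding of the first $i$ symbols is correct unless at least a quarter of some interval $[j,i]$ is corrupted. Decoding takes time $2^{O(B)}$.

Start a copy of this code at each of the steps $1,B+1,2B+1,\dots$, so that at most two copies are active at once. At step $t$, the copy started at step $s$ is fed the latest increment of the counter (two bits) and the $(t-s+1)$-th lowest bit of $\ell_s$. The receiver decodes the oldest active copy. That copy either started at step 1 or already contains all of $\ell_s$, so it determines $\ell_t$. ∎

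### 2.2 The scheme

Let $M=2^\mu$ be the least power of two with $M\ge2/\sqrt\epsilon$. Set
$$k=\lceil2\epsilon n\rceil,\qquad D=276,\qquad \kappa=92\mu\quad(\text{so that }3\kappa=D\mu),$$
$$m=16DM,\qquad r=16D(M-1),\qquad R=\lceil n/r\rceil+48k .$$
Extend $\Pi$ to length $Rr$ by alternating rounds in which zeros are sent.

**Setup.** Alice samples a seed for a string of bias $2^{-7\kappa k}$. The string is read as matrices $H_1,\dots,H_R\in\mathbb F_2^{\kappa\times Rm}$. She sends the seed in a good code that corrects $k$ errors, while Bob sends dummy bits in his turns. This takes $O(k\log(1/\epsilon))$ rounds.

**State.** Each party keeps a stack of *records* $(i,f,\omega)$, initially empty. Here $i$ is the iteration in which the record was pushed, $f\in\mathbb F_2^{D\mu}$ is a fingerprint, and $\omega\in\mathbb F_2^m$ is a view. Each record determines an $r$-bit *block*, defined in step 2 below. The *transcript* of a stack is the concatenation of its blocks.

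A stack is encoded by three vectors $\xi^1,\xi^2,\xi^3\in(\mathbb F_2^m)^R$. If the stack contains a record $(i,f,\omega)$, their $i$-th components are $1$, $f$ and $\omega$ respectively, padded with zeros. All other components are zero.

**Iteration $t=1,\dots,R$.** Each party does the following.

1. Compute the *fingerprint* $f=(H_t\xi^1,H_t\xi^2,H_t\xi^3)$. Read it as $D$ numbers $f_1,\dots,f_D\in\{1,\dots,M\}$.

2. Communicate for a *window* of $m$ rounds. The window has $D$ segments, each made of $M$ slots of 16 rounds.
   - In segment $i$, treat slot $f_i$ as a *probe*. Follow the alternating order, sending a freshly tossed coin in each of your 8 rounds and listening in the other 8.
   - In all other slots, run $\Pi$, continuing from the transcript of your stack. The run is paused during your probes.

   Let $\omega$ be the $m$ bits you sent or heard. Your *tag* is the restriction of $\omega$ to your $D$ probes. The remaining $r$ bits form the block.

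3. In alternating order, exchange tags and the 24 bits of Lemma 4 for the current stack heights.

4. If the received tag equals your own, *push* $(t,f,\omega)$. Otherwise, *pop* the top record if your stack is nonempty and its height is at least your estimate of the other height. Otherwise *stay*.

Finally, each party outputs the first $n$ bits of the transcript of its stack.

Slots and blocks have even length. So if $\Pi$ alternates, the simulation alternates, wherever the probes are placed. Each iteration takes $r+O(1)$ rounds, so
$$N=R\,(r+O(1))+O(k\log(1/\epsilon))=n+O(n/M+kM)=(1+O(\sqrt\epsilon))\,n .$$
For small $\epsilon$ we have $N\le2n$. Hence there are at most $k$ flips, and Bob decodes the seed correctly. The running time is polynomial.

### 2.3 Analysis

Fix the inputs and the adversary. Call iteration $t$

- *noisy* if at least a quarter of the iterations in some interval $[s,t]$ contain a flip;
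- a *collision* if the stacks differ at its start but the fingerprints agree;
- a *miss* if the fingerprints differ but the two tags agree.

An iteration is *bad* if it is of one of these types. It is *regular* if it is not bad and starts with equal stacks.

Every iteration that contains a flip is noisy. There are at most $4k$ noisy iterations, because they can be covered greedily from the right by disjoint intervals of the kind in the definition.

**Lemma 5.** Suppose that $b$ of the first $T$ iterations are bad. Then at most $3b$ of these $T$ iterations are irregular, and afterwards the stacks have a common prefix of at least $T-4b$ records.

*Proof.* Let $\lambda$ be the total number of records in the two stacks above their longest common prefix. Initially $\lambda=0$. There are three cases.

- In a regular iteration, the parties follow the same schedule without flips and push the same record.
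- In an iteration that is neither bad nor regular, the tags differ and are delivered correctly, and both height estimates are correct. So the taller stack is popped, or both are if their heights are equal. Then $\lambda$ decreases and the common prefix is unchanged.
- In a bad iteration, $\lambda$ grows by at most 2 and the common prefix shrinks by at most 1.

Since $\lambda\ge0$, the second case occurs at most $2b$ times. Both claims follow. ∎

**Lemma 6 (probes).** Except with probability $2^{-k}$, fewer than $k$ of the first $36k$ iterations with different fingerprints are misses.

*Proof.* Condition on everything before an iteration. This determines both fingerprints. Suppose they differ in coordinate $i$, and by symmetry suppose that Alice's probe in segment $i$ is the later one.

When her probe begins, the $i$-th 16-bit piece of Bob's tag is already fixed. Eight prescribed bits of the $i$-th piece of her own tag are coins that she has not yet tossed. So the tags agree with conditional probability at most $2^{-8}$, whatever the adversary does.

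The probability in the lemma is therefore at most $\binom{36k}{k}2^{-8k}\le(36e/256)^k\le2^{-k}$. ∎

The adversary knows the matrices $H_t$, so we bound collisions by a union bound. A *scenario* consists of:

- a vector $\eta\in(\mathbb F_2^m)^R$ with at most $k$ nonzero bits;
- a sequence of $R$ pairs of moves from $\{\text{push},\text{pop},\text{stay}\}$, at most $36k$ of which differ from (push, push);
- a vector $\phi\in(\mathbb F_2^{D\mu})^R$ with at most $2k$ nonzero components.

The moves determine the sets $S_t^A,S_t^B$ of iteration numbers on the two stacks at the start of iteration $t$. (Popping an empty stack does nothing.) Write $x|_S$ for $x$ with its components outside $S$ set to zero. With the same padding as before, define
$$\zeta_t=\begin{cases}\mathbf 1_{S_t^A}+\mathbf 1_{S_t^B}&\text{if }S_t^A\ne S_t^B,\\ \phi|_S&\text{if }S_t^A=S_t^B=S\text{ and }\phi|_S\ne0,\\ \eta|_S&\text{if }S_t^A=S_t^B=S\text{ and }\phi|_S=0.\end{cases}$$
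These vectors depend only on the scenario.

**Lemma 7.** Except with probability $2^{-k}$ over the seed, every scenario has fewer than $7k$ indices $t$ with $\zeta_t\ne0$ and $H_t\zeta_t=0$.

*Proof.* Fix a scenario and $7k$ indices with $\zeta_t\neq0$. The equations $H_t\zeta_t=0$ are $7\kappa k$ linearly independent conditions on the small-bias string. They all hold with probability at most $2\cdot2^{-7\kappa k}$.

A set of size at most $2n$ has at most $(2en/k)^k\le Q:=(e/\epsilon)^k$ subsets of size at most $k$. It therefore has at most $Q^j$ subsets of size at most $jk$. Since $8R\le Rm\le2n$, there are at most

- $Q$ choices for $\eta$,
- $Q^{36}$ choices for the moves,
- $Q^22^{6\kappa k}$ choices for $\phi$, and
- $Q^7$ choices for the indices.

Using $M^2\ge4/\epsilon$, the total probability is at most
$$2\,Q^{46}\,2^{-\kappa k}=2\,(Q/M^{2k})^{46}\le2\,(e/4)^{46k}\le2^{-k}.\qquad∎$$

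**Proof of Theorem 1.** The conclusions of Lemmas 6 and 7 both hold except with probability $2^{1-k}\le2^{-\epsilon n}$. Assume that they hold. We claim that there are fewer than $12k$ bad iterations.

Suppose not, and choose $T$ so that exactly $12k$ of the first $T$ iterations are bad. Consider only these $T$ iterations. By Lemma 5, at most $36k$ of them are irregular. Every iteration with different fingerprints is irregular, so by Lemma 6 there are fewer than $k$ misses.

Build a scenario from the execution:

- Let $\eta$ record the flips in the first $T$ windows.
- Take the actual moves, followed by (push, push) after iteration $T$.
- Let $\phi_i$ be the sum of the two fingerprints if $i\le T$ and both parties pushed in iteration $i$. Otherwise let $\phi_i=0$.

If $\phi_i\neq0$, then iteration $i$ was a miss or contained a flip. So $\phi$ has at most $2k$ nonzero components, and this is a valid scenario.

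Let $t\le T$ be a collision. We check that $\zeta_t$ is a nonzero vector of the form $\xi^j_A+\xi^j_B$.

- If $S_t^A\ne S_t^B$, then $\zeta_t=\xi^1_A+\xi^1_B\neq0$.
- If both sets equal $S$, then both parties pushed in every iteration $i\in S$, so $\phi|_S=\xi^2_A+\xi^2_B$. If this vector is nonzero, it is $\zeta_t$.
- Otherwise, in every iteration $i\in S$ the parties had the same fingerprint and the same height $|S\cap[1,i)|$. So they agreed on the speaker in every round of that window, and their views differ exactly by $\eta_i$. Hence $\zeta_t=\eta|_S=\xi^3_A+\xi^3_B$. This is nonzero because the stacks differ.

The fingerprints agree in iteration $t$, so $H_t\zeta_t=0$. By Lemma 7 there are fewer than $7k$ collisions. The number of bad iterations is then less than $4k+k+7k=12k$, a contradiction.

By the claim and Lemma 5, the final stacks share a prefix of at least $R-48k\ge n/r$ records. In the transcript of this prefix, each bit was computed by its speaker from its input and the preceding bits of that same transcript. So it is a prefix of the noiseless transcript, and both outputs are correct. ∎

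**Remark 8 (larger alphabets).** Theorem 1 also holds when $\Pi$ and the channel share an alphabet $\Sigma$. Write symbols as $b=\lceil\log|\Sigma|\rceil$ bits inside views. Give each $H_t$ another $b$ rows, and use bias $2^{-7(\kappa+b)k}$. Append the $3b$ extra hash bits to the tag, at a cost of $O(1)$ symbols, and require them to agree in the definition of a collision. In Lemma 7 the number of scenarios grows by a factor of at most $2^{bk}$, while each probability bound shrinks by $2^{-7bk}$. Sending the seed as $\lfloor\log|\Sigma|\rfloor$ parallel binary codewords still takes $O(k\log(1/\epsilon))$ rounds. The rest of the proof is unchanged.

## 3. Proof of Theorem 2

The notation of this section is independent of Section 2. Throughout, $\epsilon$ is sufficiently small.

### 3.1 Setting

**Pointer chasing.** Take the complete binary tree of depth $n$, in which $u$ has children $u0$ and $u1$. Alice owns the internal nodes of even depth and Bob those of odd depth. The inputs $X$ and $Y$ assign independent uniform bits, called *labels*, to Alice's and Bob's nodes respectively. Following the labels from the root gives a path $Z_0,\dots,Z_n=Z$. The protocol announces the labels along this path, so its transcript is $Z$.

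Let $A_u$ be the event that all of Alice's labels at proper ancestors of $u$ point towards $u$. Define $B_u$ likewise for Bob. Then $u$ lies on the path exactly when $A_u\cap B_u$ holds. Let $O_u=A_u$ if Alice owns $u$, and $O_u=B_u$ if Bob does.

**The simulation.** Suppose it fails with probability at most $\rho$. By averaging we may fix all its coins, so only the inputs and the noise are random. Put $L=8\lceil\epsilon^{-1/2}\rceil$, and add fewer than $L$ dummy rounds so that $N=JL$ for an integer $J$. Define
$$\Delta=N-n+10\rho n+1 .$$
We will prove that
$$\Delta\ge c_0J\quad\text{for an absolute constant }c_0>0.\tag{1}$$

A party's *view* is the string of bits it has sent or received. Let $\mathcal F_t$ be the pair of views after $t$ rounds. Given $\mathcal F_t$, let $\mathcal X_t$ be the set of Alice's inputs under which she would have sent her bits in her view. Define $\mathcal Y_t$ likewise for Bob.

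A given pair of views occurs exactly when $X\in\mathcal X_t$, $Y\in\mathcal Y_t$, and the noise equals the XOR of the views. So given $\mathcal F_t$, the inputs are independent and uniform on $\mathcal X_t$ and $\mathcal Y_t$. Define
$$a_t(u)=\Pr[A_u\mid\mathcal F_t],\qquad b_t(u)=\Pr[B_u\mid\mathcal F_t],\qquad p_t(u)=a_t(u)b_t(u).$$
Thus $p_t(u)$ is the conditional probability that $u$ is on the path. Note that **$a_t$ depends only on Alice's view and $b_t$ only on Bob's**. Call $u$ *heavy at time $t$* if $p_t(u)\ge3/4$.

Let $2^{-K_t}$ be the prior measure of $\mathcal X_t\times\mathcal Y_t$. Then $2^{K_{t-1}-K_t}$ is the conditional probability of the bit sent in round $t$. Hence $K_t$ is nondecreasing and
$$\mathbb E\big[2^{K_t-K_{t-1}}\mid\mathcal F_{t-1}\big]\le2.\tag{2}$$
In particular $\mathbb EK_N\le N$.

### 3.2 Wasted information

For a node $u$ of Alice, put
$$\delta_t(u)=1-h\!\left(\frac{a_t(u0)}{a_t(u)}\right),\qquad\Phi_t(u)=a_t(u)\,(1-b_t(u))\,\delta_t(u),$$
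with $\delta_t(u)=0$ if $a_t(u)=0$. For a node of Bob, exchange $a$ and $b$.

**Lemma 9.** We have $(N-\mathbb EK_N)+\sum_u\mathbb E\,\Phi_N(u)\le\Delta$. Moreover, $Z$ is heavy at time $N$ with probability at least $1-10\rho$.

*Proof.* Given $\mathcal F_N$, the outputs $Z^A$ and $Z^B$ of the parties are independent. Let $\hat Z$ be the most likely value of $Z^A$ given $\mathcal F_N$. Then $\Pr[Z^A=\hat Z]\ge\Pr[Z^A=Z^B]\ge1-\rho$, and so $\Pr[\hat Z\ne Z]\le2\rho$.

By Markov's inequality, $\hat Z$ fails to be heavy with probability at most $8\rho$. This gives the second claim. By Fano's inequality, $H(Z\mid\mathcal F_N)\le1+2\rho n$.

Now fix a value of $\mathcal F_N$, and let $H'$ denote entropy under this conditioning. Order Alice's nodes by depth, so that $A_u$ is determined by the labels preceding $u$. By the chain rule, the negative logarithm of the prior measure of $\mathcal X_N$ equals
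$$\sum_{u\text{ of Alice}}\big(1-H'(X_u\mid X_{<u})\big)\ \ge\sum_{u\text{ of Alice}}\big(1-H'(X_u\mid\mathbf 1_{A_u})\big)\ \ge\sum_{u\text{ of Alice}}a_N(u)\delta_N(u).$$
The same holds for Bob. The chain rule along the path, with the conditional independence of $X$ and $Y$, gives
$$n-H'(Z)=\sum_up_N(u)\delta_N(u).$$
Together these give $K_N\ge n-H'(Z)+\sum_u\Phi_N(u)$. Take expectations. ∎

Let $q=2^{-0.99}$, which is slightly more than $1/2$. A node $u$ of Alice is *exposed at time $t$* if
$$b_t(u)\le0.9\qquad\text{and}\qquad\max\{a_t(u0),a_t(u1)\}>q\,a_t(u).$$
For a node of Bob, exchange $a$ and $b$. Informally, the label of $u$ is noticeably biased while the other party may still steer the path away from $u$.

Let $\tau_u$ be the first time at which $u$ is exposed, or $\infty$ if there is none. Put
$$U=\#\{u:\ \tau_u\le N\text{ and }O_u\text{ holds}\}.$$

**Lemma 10.** $\mathbb EU\le C_1\Delta$, where $C_1=10/(1-h(q))$.

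*Proof.* The function $\psi(x,y)=(x+y)\big(1-h(\tfrac x{x+y})\big)$ is nonnegative and homogeneous of degree one. It is convex, being the perspective of the convex function $1-h$. For a node $u$ of Alice, conditional independence gives
$$\Phi_t(u)=\psi\big(\Pr[A_{u0}\setminus B_u\mid\mathcal F_t],\ \Pr[A_{u1}\setminus B_u\mid\mathcal F_t]\big).$$
This is a convex function of a martingale, so $\Phi_t(u)$ is a nonnegative submartingale.

Whenever $u$ is exposed, $\Phi_t(u)\ge a_t(u)/C_1$. By optional stopping,
$$C_1\,\mathbb E\,\Phi_N(u)\ \ge\ \mathbb E\big[a_{\tau_u}(u)\,\mathbf 1_{\tau_u\le N}\big]=\Pr[A_u,\ \tau_u\le N].$$
Bob's nodes are symmetric. Sum over $u$ and apply Lemma 9. ∎

The next lemma uses the alternation of the owners.

**Lemma 11.** Let $u_0,\dots,u_\ell$ be a downward path. Suppose that at time $t$ the node $u_0$ is not heavy and at most $\Lambda$ of $u_0,\dots,u_{\ell-1}$ are exposed. Then $p_t(u_\ell)\le q^{\ell-1-2\Lambda}$.

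*Proof.* Since $0.9^2>3/4$, we may assume by symmetry that $b_t(u_0)\le0.9$. Both $a_t$ and $b_t$ are nonincreasing along the path. So the step out of any unexposed node of Alice multiplies $a_t$ by at most $q$. After the first such step we have $a_t\le q<0.9$. From then on, the step out of any unexposed node of Bob multiplies $b_t$ by at most $q$.

The remaining steps leave either an exposed node, or a node of Bob that has no unexposed node of Alice before it on the path. Each node of the second kind is $u_0$ or directly follows an exposed node. So at most $2\Lambda+1$ steps remain. ∎

### 3.3 Most windows advance along the path

Window $j$ consists of rounds $(j-1)L+1,\dots,jL$. Let $F_j$ be the largest $d$ such that $Z_d$ is heavy at one of the times $0,L,\dots,jL$. Then $F_0=0$. Define
$$G_j=F_j-F_{j-1},\qquad I_j=K_{jL}-K_{(j-1)L},\qquad\Lambda_j=\#\{d\in[F_{j-1},F_j):\tau_{Z_d}\le N\}.$$
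The event $O_u$ holds for every internal node on the path, so $\sum_j\Lambda_j\le U$.

Call window $j$ *typical* if

1. it contains no flip,
2. $|I_j-L|\le0.1$,
3. $\Lambda_j=0$, and
4. $G_j\ge0.8L$.

**Lemma 12.** There is an absolute constant $c_1>0$ such that if $\Delta\le c_1J$, then the expected number of typical windows is at least $0.8J$.

*Proof.* In expectation, at most $\epsilon LJ$ windows violate condition 1. By Lemma 10, at most $C_1\Delta$ violate condition 3.

For condition 2, let $g(x)=2^x-1-x\ln2$. This function is nonnegative, and it is bounded away from zero for $|x|\ge0.1$. By (2), $\mathbb E\,2^{I_j-L}\le1$. So by Lemma 9,
$$\sum_j\mathbb E\,g(I_j-L)\le(N-\mathbb EK_N)\ln2\le\Delta .$$
Hence $O(\Delta)$ windows violate condition 2 in expectation.

For condition 4, we first show that
$$\sigma_j:=I_j/0.99+3+2\Lambda_j-G_j\ \ge\ 0.\tag{3}$$
This is clear if $G_j=0$. Otherwise put $s=(j-1)L$ and $z=Z_{F_j}$. Then $z$ is heavy at time $s+L$, and $Z_{F_{j-1}+1}$ is not heavy at time $s$.

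For each fixed $u$, the number $2^{-K_t}p_t(u)$ is the prior measure of $(\mathcal X_t\times\mathcal Y_t)\cap A_u\cap B_u$, so it is nonincreasing in $t$. Combining this with Lemma 11 gives
$$\tfrac34\,2^{-I_j}\le p_s(z)\le q^{G_j-2-2\Lambda_j}.$$
Taking logarithms proves (3).

By Lemma 9, $\mathbb E\sum_jG_j=\mathbb EF_J\ge(1-10\rho)n\ge N-\Delta$. So for large $L$ and $c_1\le1$,
$$\mathbb E\sum_j\sigma_j\le N/99+3J+(2C_1+1)\Delta\le0.02N .$$
A window that satisfies condition 2 but violates condition 4 has $\sigma_j\ge0.2L$. By (3), the expected number of such windows is at most $0.1J$.

Altogether, at most $(0.1+\epsilon L+O(c_1))J$ windows are atypical in expectation. This is at most $0.2J$ when $\epsilon$ and $c_1$ are small. ∎

### 3.4 One flip exposes many nodes

Let $U_j$ be the number of nodes $u$ such that $O_u$ holds and $(j-1)L<\tau_u\le jL$. Then $\sum_jU_j\le U$.

**Lemma 13.** Put $s=(j-1)L$ and fix a value of $\mathcal F_s$. Let $\pi$ be the conditional probability that window $j$ is typical. Then
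$$\mathbb E[U_j\mid\mathcal F_s]\ \ge\ \tfrac3{32}\,\epsilon L^2\,(0.69\,\pi-0.5).$$

*Proof.* For $v,w\in\{0,1\}^L$, let $\alpha_v$ be the fraction of $\mathcal X_s$ that remains consistent when Alice's view is extended by $v$. Define $\beta_w$ likewise for Bob. Let $a^v$ and $b^w$ be the resulting functions $a_{s+L}$ and $b_{s+L}$. If $v$ and $w$ are at Hamming distance $d$, then the views in the window equal $(v,w)$ with conditional probability
$$\alpha_v\beta_w\,\epsilon^d(1-\epsilon)^{L-d}.\tag{4}$$
Put $P(v)=\alpha_v\beta_v$. The noiseless continuations partition $\mathcal X_s\times\mathcal Y_s$, so for every node $x$,
$$\sum_vP(v)\,a^v(x)\,b^v(x)=p_s(x).\tag{5}$$

*Step 1: good strings.* Call $v$ *good* if $2^{-L-0.1}\le P(v)\le2^{-L+0.1}$ and there is a downward path $\gamma(v)$ with $L/4$ edges, from a node $y(v)$ to a node $z(v)$, such that

- (a) $a^v(z(v))\,b^v(z(v))\ge3/4$;
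- (b) $p_s(y(v))\le2^{-L/2-1}$;
- (c) $\tau_u>s$ for every node $u\ne z(v)$ of $\gamma(v)$.

This property depends only on $\mathcal F_s$ and $v$. Fix one such path for each good $v$, and let $\mathcal G$ be the set of good strings.

If the window is typical, then its common view $v$ is good. Indeed, $P(v)=2^{-I_j}$, and we can take $z(v)=Z_{F_j}$ and $y(v)=Z_{F_j-L/4}$. Property (a) holds because $G_j>0$, and (c) holds because $\Lambda_j=0$. For (b), apply Lemma 11 starting from $Z_{F_{j-1}+1}$ to get
$$p_s(y(v))\le q^{0.55L-2}\le2^{-L/2-1}.$$
Therefore $\pi\le|\mathcal G|\,2^{-L+0.1}$, which gives $|\mathcal G|\ge0.93\,\pi\,2^L$.

*Step 2: many neighbouring strings lead to different branches.* Colour each good $v$ by the first node $x$ on the path from the root to $y(v)$ that has $p_s(x)\le2^{-L/2-1}$. Of two distinct colours, neither is an ancestor of the other.

By (a), each string of colour $x$ contributes at least $\frac34\,2^{-L-0.1}$ to the sum (5). So each colour class has at most $2^{L/2}$ elements.

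The edge-isoperimetric inequality [Har64] says that a set $S\subseteq\{0,1\}^L$ spans at most $\frac12|S|\log|S|$ edges of the hypercube. So at most $L|\mathcal G|/4$ edges join good strings of the same colour. At least $L2^{L-1}-L(2^L-|\mathcal G|)$ edges have both ends in $\mathcal G$. Hence the number of edges joining good strings of different colours is at least
$$L\big(\tfrac34|\mathcal G|-2^{L-1}\big)\ \ge\ L\,2^L(0.69\,\pi-0.5).\tag{6}$$

*Step 3: each such edge is realised by one flip.* Let $\{v,w\}$ be such an edge. By (4) and the AM–GM inequality, the views are $(v,w)$ or $(w,v)$ with probability
$$\epsilon(1-\epsilon)^{L-1}(\alpha_v\beta_w+\alpha_w\beta_v)\ \ge\ 2\epsilon(1-\epsilon)^{L-1}\sqrt{P(v)P(w)}\ \ge\ \epsilon\,2^{-L}.\tag{7}$$

*Step 4: the cost of that flip.* Suppose Alice's view is $v$ and Bob's is $w$; the other order is the same with the names exchanged. Then $a_{s+L}=a^v$ and $b_{s+L}=b^w$. By (a),
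$$a^v(z(v))\ge3/4\qquad\text{and}\qquad b^w(z(w))\ge3/4 .$$
The colours differ, so the paths from the root to $z(v)$ and $z(w)$ split at a proper ancestor of both $y(v)$ and $y(w)$.

Suppose first that Bob owns the splitting node. Let $u\neq z(v)$ be one of the $L/8$ nodes of Alice on $\gamma(v)$, and let $u'$ be its successor on $\gamma(v)$.

- The events $B_u$ and $B_{z(w)}$ are disjoint, so $b^w(u)\le1/4$.
- We have $a^v(u')\ge3/4>q\,a^v(u)$.

Thus $u$ is exposed at time $s+L$, and by (c) we have $s<\tau_u\le s+L$. Also $\Pr[O_u\mid\mathcal F_{s+L}]=a^v(u)\ge3/4$.

If Alice owns the splitting node, the same argument applies to the $L/8$ nodes $u\neq z(w)$ of Bob on $\gamma(w)$. In both cases
$$\mathbb E[U_j\mid\mathcal F_{s+L}]\ge3L/32.\tag{8}$$

Different edges correspond to disjoint events. Combining (6), (7) and (8) proves the lemma. ∎

**Proof of Theorem 2.** Suppose that $\Delta\le c_1J$. By Lemmas 10, 12 and 13, and since $\epsilon L^2\ge64$,
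$$C_1\Delta\ \ge\ \sum_j\mathbb EU_j\ \ge\ \tfrac3{32}\,\epsilon L^2\,(0.69\cdot0.8-0.5)\,J\ \ge\ 0.3\,J .$$
So in every case (1) holds with $c_0=\min\{c_1,\,0.3/C_1\}$.

Now let $c=c_0/1000$, $\rho=c\sqrt\epsilon$ and $n\ge1/(c\epsilon)$. Since $\Delta\ge0$, we have $N\ge n/2$. Since $L\le16/\sqrt\epsilon$, it follows that $J\ge\sqrt\epsilon\,n/32$. Also $L+1\le17/\sqrt\epsilon\le17c\sqrt\epsilon\,n$.

By (1), the length of the simulation before padding is at least
$$n+c_0J-10\rho n-1-L\ \ge\ n+\left(\frac{c_0}{32}-27c\right)\sqrt\epsilon\,n\ \ge\ (1+c\sqrt\epsilon)\,n.\qquad∎$$
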